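\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\uu}{\mathrm{u}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Exponential screening in the reduced Hartree--Fock model]{Charges in the reduced Hartree--Fock model are screened exponentially at every positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the reduced Hartree--Fock equation with Coulomb interaction in $\R^3$ for infinitely many nuclei. These may be point charges in any arrangement without arbitrarily dense clusters or arbitrarily large holes. No periodicity or smallness is assumed. At every positive temperature, we prove that there is exactly one solution and that the effect of any change of the nuclei decays exponentially in space. The proof combines a uniform coercivity bound for the linearized equation with an exponential scaling and an a priori bound on the potential. It also shows that the Kerker iteration converges globally at a rate independent of the system size, and that finite neutral samples approach the infinite system exponentially fast. At zero temperature we obtain existence, and for stationary random nuclei a stationary solution.
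\end{abstract}

\maketitle

\noindent\textbf{Mathematics subject classifications (2020).} 35Q40, 35J10, 81V74, 82B10

\section{Introduction}\label{sec:intro}

\noindent We consider a quantum gas of electrons in the field of fixed nuclei. The nuclear charge is a measure $m\ge0$ on $\R^3$, for instance a sum of point masses. In the reduced Hartree--Fock (rHF) model, which is Kohn--Sham theory without exchange and correlation, the equilibrium at inverse temperature $\beta>0$ solves
\begin{equation}\label{eq:rhf}
-\Delta V=\rho_V-m,\qquad \rho_V(x)=f_\beta(-\Delta+V)(x,x),\qquad f_\beta(\lambda)=\frac1{1+e^{\beta\lambda}} .
\end{equation}
Here $\rho_V$ is the electron density. The potential $V$ includes the Fermi level, and physical constants have been scaled out. Our only hypothesis on the nuclei is the one used in \cite{CLL98} for Thomas--Fermi type models.

\begin{assumption}\label{as:m}
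The measure $m$ is nonnegative, and there are $K,k,R>0$ such that $m(B_1(x))\le K$ and $m(B_R(x))\ge k$ for all $x\in\R^3$.
\end{assumption}

We show that \eqref{eq:rhf} is then uniquely solvable and that the solution depends on distant nuclei only through exponentially small terms. This property is known as screening, or as the nearsightedness of electronic matter \cite{PK05}. It is the premise of linear-scaling and embedding methods and of interatomic potentials with a finite cutoff. The difficulty is the long range of the Coulomb force. The potentials of $m$ and of $\rho_V$ are both infinite, so even the existence of a solution depends on screening.

For orbital-free models the problem is well understood. After the work of Lieb and Simon on Thomas--Fermi theory \cite{LS77}, Catto, Le Bris and Lions \cite{CLL98} proved existence and uniqueness for the Thomas--Fermi--von Weizs\"acker model under Assumption~\ref{as:m}. In that model, defects are neutral \cite{CE11} and their influence decays exponentially \cite{NO17}. These proofs use that the density solves a scalar elliptic equation. For tight-binding models, locality is known without self-consistency \cite{CO16}, or with short-range self-consistency under a stability hypothesis \cite{Th20}.

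The rHF model has been solved on bounded domains \cite{Ni93}, for perfect crystals \cite{CLL01}, and for local defects in insulating crystals \cite{CDL08}. At positive temperature, the closest results known to us are perturbative. Levitt \cite{Le20} treats a \emph{small} defect in a periodic crystal. He proves total screening in polynomially weighted spaces and local convergence of the Kerker iteration. Chenn and Zhang \cite{CZ22} construct a stationary solution for a \emph{small} random background of Anderson type. At zero temperature, Canc\`es, Lahbabi and Lewin \cite{CLL13} construct energy minimizers for random nuclei. They derive the self-consistent equation and the thermodynamic limit for the short-range Yukawa interaction only.

Our results hold for the Coulomb interaction and all nuclei as in Assumption~\ref{as:m}.
\begin{enumerate}
\item For every $\beta<\infty$, equation \eqref{eq:rhf} has a unique uniformly locally square-integrable solution. Perturbations of any size are screened exponentially, and the damped Kerker iteration converges globally (Theorem~\ref{thm:main}). Assumption~\ref{as:m} is also necessary for such a solution to exist (Remark~\ref{rem:nec}).
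\item For every $\beta<\infty$, this solution is the thermodynamic limit of finite neutral samples, with an exponential rate (Theorem~\ref{thm:finite}).
\item At zero temperature a solution exists, and for stationary random nuclei it can be chosen stationary (Theorem~\ref{thm:zero}). For smeared nuclei, it follows that every minimizer of the energy per unit volume solves the self-consistent equation (Corollary~\ref{cor:min}).
\end{enumerate}

The strategy comes from the work of G\"ottlich, Schaller and Worthmann \cite{GSW24} on optimal control. They observe that an optimality system can be invertible uniformly in the domain size even if the state equation, e.g., the Poisson equation, is not. An exponential scaling and a Neumann series then turn the uniform bound into decay. We apply this with the electrons in the role of the control. For resolvents, such scalings go back to Combes and Thomas \cite{CT73}. The monotonicity of $V\mapsto\rho_V$ is used in \cite{Ni93}, and for periodic potentials the invertibility of the linearized equation is proved in \cite{Le20} by Bloch theory. Our new ingredients are a coercivity bound that needs no periodicity (Theorem~\ref{thm:coercive}) and barriers that replace the maximum principle (Lemma~\ref{lem:barrier}).

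Section~\ref{sec:motivation} explains the mechanism. Section~\ref{sec:main} treats the infinite system at positive temperature, Section~\ref{sec:finite} finite samples, and Section~\ref{sec:zero} zero temperature. Section~\ref{sec:conclusion} lists open questions.

\medskip\noindent\textbf{Notation.} We write $\|\cdot\|$ for the norm of $L^2(\R^3)$ and of operators on it, and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. The uniformly local spaces $L^2_\uu$ and $H^j_\uu$ carry the norms $\sup_x\|\cdot\|_{L^2(B_1(x))}$ and $\sup_x\|\cdot\|_{H^j(B_1(x))}$. Potentials are real, and $H_V=-\Delta+V$. The density $\rho_\gamma$ of an operator $\gamma\ge0$ is defined by $\int\eta^2\rho_\gamma=\tr(\eta\gamma\eta)$ for all bounded real $\eta$ with compact support. Thus $\rho_V$ is the density of $f_\beta(H_V)$. For open $\Omega\subset\R^3$, $H_V^\Omega$ is the Dirichlet realization on $\Omega$. Functions of it are extended by zero, and $\rho_V^\Omega$ is the density of $f_\beta(H_V^\Omega)$. Finally,
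\[
Y(x)=\frac{e^{-|x|}}{4\pi|x|},\qquad V_m=-Y*m,
\]
so that $Y$ is the kernel of $(1-\Delta)^{-1}$ and $\int Y=1$. We write $Y(r)$ for its value at $|x|=r$.

\section{Motivation: Screening as optimal control}\label{sec:motivation}

\noindent This section is informal and is not used in the proofs.

\medskip\noindent\textbf{Frozen electrons: no screening.} If the density is held fixed, an additional point charge changes $V$ by a multiple of $1/|x|$. A bounded perturbation of $m$ on a large domain may have an arbitrarily large effect. The reason is that $\|\nabla v\|$ controls $\|v\|$ only with a constant that grows with the domain.

\medskip\noindent\textbf{Local response: exponential decay.} In Thomas--Fermi theory one has $\rho=F(V)$ with a decreasing function $F$. Linearizing at a constant solution gives the operator $-\Delta+|F'(V)|$, whose Green's function decays exponentially. The nonlinear equation can be handled by the maximum principle.

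\medskip\noindent\textbf{Quantum response.} Formally, \eqref{eq:rhf} is the optimality system of
\[
\min_{0\le\gamma\le1}\ \tfrac12\|\nabla V\|^2+\tr(-\Delta\gamma)-\beta^{-1}\mathrm{Ent}(\gamma)\quad\text{subject to}\quad-\Delta V=\rho_\gamma-m,
\]
where $\mathrm{Ent}$ is the fermionic entropy. This is a Poisson equation controlled by $\gamma$. Its linearization is $-\Delta+X_V$ with a nonlocal operator $X_V\ge0$. The Laplacian degenerates at low frequencies and $X_V$ at high frequencies. We show that their sum is coercive, with a constant that depends only on $\beta$ and the size of $V$. Since the problem is nonlinear, we then have to bound that size.

\section{Spatial decay of perturbations: Positive temperature}\label{sec:main}

\noindent We begin with some standard estimates. The decay of $Y$ and interior elliptic regularity give
\begin{equation}\label{eq:Y}
\|Y*g\|_{H^2_\uu}+\|Y*g\|_{L^\infty}\le C\|g\|_{L^2_\uu},\qquad \|V_m\|_{L^2_\uu}\le C\sup_x|m|(B_1(x)).
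\end{equation}
Until the end of Subsection~\ref{subsec:decay}, all potentials satisfy $\|V\|_{L^2_\uu}\le M$, and \emph{constants depend only on $M$ and $\beta$}. We have $\|V\psi\|\le\frac12\|\Delta\psi\|+C(M)\|\psi\|$, see \cite[Theorem XIII.96]{RS78} and its proof. Hence $H_V$ is self-adjoint on $H^2$, and there is $E=E(M)\ge0$ with
\begin{equation}\label{eq:H2}
H_V\ge-E,\qquad C^{-1}\|\psi\|_{H^2}\le\|(H_V+E+1)\psi\|\le C\|\psi\|_{H^2}.
\end{equation}
By the Feynman--Kac formula \cite{Si82}, $e^{-tH_V}$ has the continuous kernel
\[
p^V_t(x,y)=p^0_t(x,y)\,\mathbb E\exp\Big(-\int_0^tV(b_s)\dd s\Big),
\]
where $b$ is the Brownian bridge from $x$ to $y$. This kernel is decreasing in $V$ and dominates the Dirichlet kernels. For fixed $t>0$, with constants depending only on $M$ and $t$,
\begin{equation}\label{eq:heat}
p_t^V(x,y)^2\le Ce^{-|x-y|^2/4t},\qquad p^V_t(x,x)\ge c>0 .
\end{equation}
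Indeed, $(p_t^V)^2\le p_t^0\,p_t^{2V}$ by the Cauchy--Schwarz inequality, and $p_t^{2V}\le\|e^{-tH_{2V}/2}\|^2_{L^2\to L^\infty}\le C$ by \eqref{eq:H2} and $H^2\subset L^\infty$. The lower bound follows from Jensen's inequality, because $\mathbb E|V(b_s)|\le C(s(t-s))^{-3/4}$ is integrable over $(0,t)$.

Since $f_\beta(\lambda)\le e^{-\beta\lambda}$, the densities $\rho_V$ and $\rho_V^\Omega$ are bounded by $C$. The operator $1-\Delta$ is injective on tempered distributions. So for $V\in L^2_\uu$, equation \eqref{eq:rhf} is equivalent to
\begin{equation}\label{eq:fix}
V=\Phi(V):=V_m+Y*(V+\rho_V).
\end{equation}
For $z\in\R^3$ and $0<\mu\le1$ we use the weight $\theta=\theta_{z,\mu}=e^{-\mu\phi}$, where $\phi(x)=(1+|x-z|^2)^{1/2}$. Then $\theta(-\Delta)\theta^{-1}=-\Delta+D$ with
\begin{equation}\label{eq:D}
D=-2\mu\nabla\phi\cdot\nabla-\mu\Delta\phi-\mu^2|\nabla\phi|^2,\qquad \|Dv\|\le6\mu\|v\|_{H^1}.
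\end{equation}

\subsection{Bounds on the linearized equation, uniform in the potential}

\noindent Let $\mathcal C$ be the positively oriented boundary of the sector
\[
\{\xi\in\mathbb C:\ |\mathrm{Im}\,\xi|\le\kappa(\mathrm{Re}\,\xi+E+1)\},\qquad \kappa=\frac{\pi}{2\beta(E+1)}.
\]
On this sector $f_\beta$ has no poles or zeros and decays exponentially. Put $G_\xi=(\xi-H_V)^{-1}$. For $\xi\in\mathcal C$ and $\lambda\ge-E$ we have $\lambda+E+1\le C|\xi-\lambda|$. Hence
\begin{equation}\label{eq:cauchy}
\sup_{\xi\in\mathcal C}\|G_\xi\|_{L^2\to H^2}\le C,\qquad f_\beta(H_V)=\frac1{2\pi i}\int_{\mathcal C}f_\beta(\xi)G_\xi\dd\xi .
\end{equation}

\begin{lemma}\label{lem:response}
There is $\nu\in(0,1]$ such that, for all $\xi\in\mathcal C$, the resolvent has a kernel with
\begin{equation}\label{eq:G}
\sup_x\int|G_\xi(x,y)|^2e^{2\nu|x-y|}\dd y\le C .
\end{equation}
The kernel $X_V(x,y)=-\frac1{2\pi i}\int_{\mathcal C}f_\beta(\xi)G_\xi(x,y)^2\dd\xi$ is real and symmetric, and
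\begin{equation}\label{eq:X}
\sup_x\int|X_V(x,y)|e^{\nu|x-y|}\dd y\le C .
\end{equation}
For two potentials $V_1,V_2$ and $w=V_1-V_2$,
\begin{equation}\label{eq:secant}
\rho_{V_1}-\rho_{V_2}=-Xw,\qquad X:=\int_0^1X_{V_2+tw}\dd t .
\end{equation}
\end{lemma}

\begin{proof}
Let $g\in L^2$, $\psi=G_\xi g$ and $\theta=\theta_{x,\nu}$. Then $\theta\psi=G_\xi(\theta g+D\theta\psi)$. For small $\nu$, \eqref{eq:D} and \eqref{eq:cauchy} let us absorb the last term. This gives $|\psi(x)|\le C\|\theta\psi\|_{H^2}\le C\|\theta g\|$, and \eqref{eq:G} follows by duality. As $H_V$ is real, $G_\xi(x,y)=G_\xi(y,x)=\overline{G_{\bar\xi}(x,y)}$. The claims on $X_V$ follow.

Let $G^t_\xi$ be the resolvent for $V_2+tw$, and let $\eta$ be bounded with compact support. By \eqref{eq:G} and $w\in L^2_\uu$, the operators $\eta G_\xi^t$ and $wG_\xi^t\eta$ are Hilbert--Schmidt. By \eqref{eq:cauchy}, $wG^t_\xi$ is bounded. All three bounds are uniform in $t$ and $\xi$. The identity $G_\xi^t-G_\xi^s=(t-s)G_\xi^twG_\xi^s$ shows that $t\mapsto\eta G^t_\xi$ is Lipschitz in Hilbert--Schmidt norm, and that
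\[
\int\eta^2\,\frac{\rho_{V_2+tw}-\rho_{V_2+sw}}{t-s}=\frac1{2\pi i}\int_{\mathcal C}f_\beta(\xi)\tr\big(\eta G^t_\xi\,wG^s_\xi\eta\big)\dd\xi .
\]
The right-hand side is bounded and tends to $-\int\eta^2X_{V_2+sw}w$ as $t\to s$. Integrating over $s$ proves \eqref{eq:secant}.
\end{proof}

By \eqref{eq:X} and Schur's test, $X_V$ is bounded on $L^2$. The next theorem takes the place of the domain-uniform bound in \cite{GSW24}.

\begin{theorem}\label{thm:coercive}
There is $\alpha\in(0,1]$, depending only on $M$ and $\beta$, such that
\[
\|\nabla v\|^2+\langle v,X_Vv\rangle\ge\alpha\|v\|_{H^1}^2\qquad\text{for all }v\in H^1(\R^3).
\]
The same bound holds for the operator $X$ in \eqref{eq:secant}.
\end{theorem}

\begin{proof}
It suffices to consider $X_V$ and real $v\in C_c^\infty$. Write $H=H_V$. The operator $(H+E+1)^{-1}v$ is Hilbert--Schmidt. Apply the spectral theorem to left and right multiplication by $H$ on the Hilbert--Schmidt operators. This yields a measure $\sigma\ge0$ on $[-E,\infty)^2$ with $\sigma(I\times J)=\|\one_I(H)v\one_J(H)\|_{\HS}^2$, such that
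\[
\tr\big(v\,g(H)\,v\,h(H)\big)=\iint g(\lambda)h(\lambda')\dd\sigma
\]
whenever $|g(\lambda)|+|h(\lambda)|\le C(\lambda+E+1)^{-1}$. The integral converges absolutely. We take $g=h=(\xi-\cdot)^{-1}$ and integrate over $\mathcal C$. Cauchy's formula gives
\[
\langle v,X_Vv\rangle=\iint\frac{f_\beta(\lambda')-f_\beta(\lambda)}{\lambda-\lambda'}\dd\sigma .
\]
The quotient equals $-f_\beta'(t)$ for some $t$ between $\lambda$ and $\lambda'$, so $-E\le t\le\lambda+\lambda'+E$. Since $-f_\beta'(t)=\beta e^{-\beta t}(1+e^{-\beta t})^{-2}$, the quotient is at least $c_0e^{-\beta\lambda}e^{-\beta\lambda'}$ with $c_0>0$. Therefore
\begin{equation}\label{eq:q}
\langle v,X_Vv\rangle\ge c_0\,q(v),\qquad q(v):=\tr\big(ve^{-\beta H}ve^{-\beta H}\big)\ge0 .
\end{equation}
By the semigroup property,
\begin{align*}
q(v)&=\iint v(x)v(y)\,p^V_\beta(x,y)^2\dd x\dd y\\
&=\int v(x)^2p^V_{2\beta}(x,x)\dd x-\frac12\iint|v(x)-v(y)|^2p^V_\beta(x,y)^2\dd x\dd y .
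\end{align*}
Using \eqref{eq:heat} and $\|v(\cdot+h)-v\|\le|h|\,\|\nabla v\|$, we obtain $q(v)\ge c_1\|v\|^2-C_1\|\nabla v\|^2$. Because $q\ge0$, we may decrease $c_0$ in \eqref{eq:q} until $c_0C_1\le\frac12$. The claim follows with $\alpha=\min\{\frac12,c_0c_1\}$.
\end{proof}

\subsection{Exponential decay of perturbations}\label{subsec:decay}

\noindent For $X$ as in \eqref{eq:secant} and $\tau>0$, define
\[
S_\tau u=(1-\tau)u+\tau\,Y*(u-Xu)=u-\tau(1-\Delta)^{-1}(-\Delta+X)u .
\]
One scaled estimate for this operator will give decay, uniqueness and existence.

\begin{lemma}\label{lem:scaled}
There are $0<\mu\le\nu/2$ and $0<\tau_0\le1$, depending only on $M$ and $\beta$, with the following property. For all $z\in\R^3$, $0<\tau\le\tau_0$, $g\in L^2_\uu$ and $u\in H^1_\uu$, the weight $\theta=\theta_{z,\mu}$ satisfies
\begin{align}
\|\theta Xg\|+\|\theta\,(Y*g)\|_{H^2}&\le C\|\theta g\|,\label{eq:wb}\\
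\|\theta S_\tau u\|_{H^1}&\le(1-\tau\alpha/2)\,\|\theta u\|_{H^1}.\label{eq:wc}
\end{align}
\end{lemma}

\begin{proof}
On $H^1$ the operator $S_\tau$ is self-adjoint, with
\[
\langle v,S_\tau v\rangle_{H^1}=\|v\|^2_{H^1}-\tau\big(\|\nabla v\|^2+\langle v,Xv\rangle\big).
\]
Choose $\tau_0\le1$ so that $\tau_0\|X\|\le1$ for all admissible $X$. Theorem~\ref{thm:coercive} then gives $0\le S_\tau\le1-\tau\alpha$.

Let $X_\theta$ have the kernel $\theta(x)X(x,y)\theta(y)^{-1}$. We have
\[
|\theta(x)/\theta(y)-1|\le e^{\mu|x-y|}-1\le(\mu/\nu)e^{\nu|x-y|}.
\]
So $\|X_\theta-X\|\le C\mu$ by \eqref{eq:X} and Schur's test. By \eqref{eq:D} and a Neumann series, $Y_\theta=(1-\Delta+D)^{-1}$ exists for small $\mu$, and $\|Y_\theta-(1-\Delta)^{-1}\|_{L^2\to H^2}\le C\mu$. Since $\theta Xg=X_\theta(\theta g)$ and $\theta(Y*g)=Y_\theta(\theta g)$, we get \eqref{eq:wb}. Moreover,
\[
\theta S_\tau u=\big(1-\tau+\tau Y_\theta(1-X_\theta)\big)(\theta u).
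\]
The operator on the right differs from $S_\tau$ by at most $C\tau\mu$ in the operator norm of $H^1$. We choose $\mu$ with $C\mu\le\alpha/2$.
\end{proof}

In the next theorem the charges may have either sign. This will let us treat a boundary as a perturbation.

\begin{theorem}\label{thm:decay}
For $i=1,2$, let $m_i$ be a signed measure with $\sup_x|m_i|(B_1(x))<\infty$. Let $V_i$ solve \eqref{eq:rhf} for $m_i$, with $\|V_i\|_{L^2_\uu}\le M$. Then, for all $z\in\R^3$ and $\theta=\theta_{z,\mu}$,
\begin{equation}\label{eq:decay}
\begin{split}
\|\theta(V_1-V_2)\|+\|\theta(\rho_{V_1}-\rho_{V_2})\|&\le C\|\theta(V_{m_1}-V_{m_2})\|\\
&\le C'\int e^{-\mu|z-y|}\dd|m_1-m_2|(y).
\end{split}
\end{equation}
The constants $\mu,C,C'$ depend only on $M$ and $\beta$.
\end{theorem}

\begin{proof}
Put $w=V_1-V_2$, $s=V_{m_1}-V_{m_2}$ and $u=w-s$. By \eqref{eq:fix} and \eqref{eq:secant}, $u=Y*(w-Xw)\in H^2_\uu$. Equivalently,
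\[
u=S_{\tau_0}u+\tau_0\,Y*(s-Xs).
\]
Lemma~\ref{lem:scaled} yields $\frac\alpha2\|\theta u\|_{H^1}\le C\|\theta s\|$. Hence $\|\theta w\|\le C\|\theta s\|$, and \eqref{eq:wb} gives the same bound for $\rho_{V_1}-\rho_{V_2}=-Xw$. Since $\mu\le\frac12$, we have $\|\theta\,Y(\cdot-y)\|\le Ce^{-\mu|z-y|}$. Minkowski's inequality gives the second estimate.
\end{proof}

\subsection{Bounds on the potential, uniform in the nuclei}

\noindent It remains to find a solution and to control $M$. We show that $\Phi$ preserves an order interval. There are two reasons for this: a deep well holds many electrons, and a high barrier holds few. With a view to Sections~\ref{sec:finite} and~\ref{sec:zero}, we allow a container and keep the bounds uniform as $\beta\to\infty$.

\begin{lemma}\label{lem:barrier}
Let $m\ge0$ with $m(B_1(x))\le K$ for all $x$. Let $\Omega\subset\R^3$ be open and $\beta\ge\beta_0>0$. Suppose $V_m-a\le V\le b$ with $a,b>0$, and put $\Psi=Y*(V+\rho^\Omega_V)$.
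\begin{enumerate}
\item[(i)] For $r,N\ge1$ there is $a_0=a_0(K,r,N)$ such that, if $a\ge a_0$, then $\Psi(x)\ge-a+N$ whenever $B_r(x)\cap\Omega$ contains a unit ball.
\item[(ii)] There is $C_a$, depending only on $a,K,\beta_0$, such that $\rho_V^\Omega\le C_a$. If $b\ge2C_a$, then $\Psi\le b+C_ab^{-1/2}$ on $\R^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H=H^\Omega_V$, $\rho=\rho_V^\Omega$ and $W=V-V_m+a\ge0$. By \eqref{eq:Y} and \eqref{eq:H2}, there are $C_K,E_0\ge0$ depending only on $K$ such that $|Y*V_m|\le C_K$ and, in the sense of forms,
\begin{equation}\label{eq:HW}
H+a+E_0\ge W\ge0 .
\end{equation}

(i) Let $B\subset B_r(x)\cap\Omega$ be a unit ball. Then
\[
\Psi(x)+a=Y*(W+\rho+V_m)(x)\ge Y(r)\int_B(W+\rho)-C_K .
\]
Fix an integer $n\ge(N+C_K)/Y(r)$. It suffices to show that $\int_BW\le n$ implies $\int_B\rho\ge n$. Take orthonormal functions $\varphi_1,\dots,\varphi_{4n}\in C_c^\infty(B)$, obtained by translating a fixed family. As $V_m\le0$,
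\[
\langle\varphi_j,(H+a+E_0)\varphi_j\rangle\le\max_l\big(\|\nabla\varphi_l\|^2+n\|\varphi_l\|_{L^\infty}^2\big)+E_0=:a_0/2 .
\]
Let $a\ge a_0$. By \eqref{eq:HW} and Markov's inequality, the spectral measure of $H$ in the state $\varphi_j$ gives mass at least $\frac12$ to $(-\infty,0]$. There $f_\beta\ge\frac12$. Hence $\int_B\rho\ge\sum_j\langle\varphi_j,f_\beta(H)\varphi_j\rangle\ge n$.

(ii) Here $C_a$ may increase from line to line. Put $t=\beta_0$ and $\Gamma=e^{-tH/2}$, and let $\bar\rho$ be the density of $\Gamma^2$. We have $f_\beta(\lambda)\le e^{-t\lambda}$ on $\R$. Monotonicity of the heat kernel gives
\[
\rho(x)\le\bar\rho(x)\le e^{ta}p_t^{V_m}(x,x)\le C_a .
\]
Let $\eta\in C_c^\infty(B_2(x))$ be a standard cutoff with $\eta=1$ on $B_1(x)$. For $\psi$ in the domain of $H$, the form of $H$ at $\eta\psi$ equals $\mathrm{Re}\langle\eta\psi,\eta H\psi\rangle+\|\psi\nabla\eta\|^2$. So \eqref{eq:HW} implies
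\[
\int W\eta^2|\psi|^2\le\mathrm{Re}\langle\eta\psi,\eta H\psi\rangle+\int\big((a+E_0)\eta^2+|\nabla\eta|^2\big)|\psi|^2 .
\]
We sum this over $\psi=\Gamma e_j$, where $(e_j)$ is an orthonormal basis, and obtain
\[
\int_{B_1(x)}W\rho\le\|\eta\Gamma\|_{\HS}\,\|\eta e^{-tH/4}\|_{\HS}\,\|He^{-tH/4}\|+C_a\le C_a .
\]
The last step uses heat kernel domination and $H\ge-a-E_0$. In particular, the bound does not depend on $b$.

If $b\ge2\|\rho\|_{L^\infty}$, then $V+\rho-b\le g:=\rho\,\one_{\{V>b/2\}}$. Since $W\ge V$, we have $g^2\le2\|\rho\|_{L^\infty}W\rho/b$. Thus $\|g\|_{L^2_\uu}\le C_ab^{-1/2}$, and $\Psi-b\le Y*g\le C_ab^{-1/2}$ by \eqref{eq:Y}.
\end{proof}

We construct the solution by the iteration
\begin{equation}\label{eq:kerker}
V^{n+1}=(1-\tau)V^n+\tau\Phi(V^n)=V^n+\tau(1-\Delta)^{-1}\big(\Delta V^n+\rho_{V^n}-m\big).
\end{equation}
This is the damped self-consistent field method with Kerker's preconditioner \cite{Ke81}. The following theorem is our main result.

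\begin{theorem}\label{thm:main}
Let Assumption~\ref{as:m} hold and let $0<\beta_0\le\beta<\infty$.
\begin{enumerate}
\item[(i)] Equation \eqref{eq:rhf} has exactly one solution $V\in L^2_\uu$. It satisfies
\begin{equation}\label{eq:apriori}
\|V-V_m\|_{H^2_\uu}+\|\rho_V\|_{L^\infty}\le C(K,k,R,\beta_0).
\end{equation}
\item[(ii)] If $m_1$ and $m_2$ satisfy Assumption~\ref{as:m}, then their solutions satisfy \eqref{eq:decay}, with $\mu>0$ and $C,C'$ depending only on $K,k,R,\beta$.
\item[(iii)] Let $V^0=V_m+U^0$ with $U^0\in H^1_\uu\cap L^\infty$. There are $\tau_0,c,C>0$, depending only on $K,k,R,\beta$ and $\|U^0\|_{L^\infty}$, such that for $0<\tau\le\tau_0$ the iterates \eqref{eq:kerker} satisfy
\[
\|V^n-V\|_{H^1_\uu}\le C(1-c\tau)^n\|V^0-V\|_{H^1_\uu}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $U^0$ be as in (iii). With the constants of Lemma~\ref{lem:barrier}, put
\[
a=\max\{a_0(K,1,1),\|U^0\|_{L^\infty}\},\qquad b=\max\Big\{a,\,2C_a,\,\Big(\frac{C_a}{kY(R)}\Big)^2\Big\},
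\]
and consider
\[
\mathcal S=\{V\in V_m+H^1_\uu:\ V_m-a\le V\le b\}.
\]
This set is convex and contains $V^0$. Its elements satisfy $\|V\|_{L^2_\uu}\le M$ with $M=M(K,a,b)$.

Assumption~\ref{as:m} gives $V_m\le-kY(R)$. For $V\in\mathcal S$, Lemma~\ref{lem:barrier} with $\Omega=\R^3$ therefore yields
\[
V_m-a\le\Phi(V)\le-kY(R)+b+C_ab^{-1/2}\le b .
\]
Also $\Phi(V)-V_m\in H^2_\uu$. Hence $\Phi_\tau=(1-\tau)\,\mathrm{id}+\tau\Phi$ maps $\mathcal S$ into itself for $0<\tau\le1$.

Take $\mu$ and $\tau_0$ from Lemma~\ref{lem:scaled} for this $M$. The norm $\sup_z\|\theta_{z,\mu}u\|_{H^1}$ is equivalent to that of $H^1_\uu$, and it makes $\mathcal S$ a complete metric space. By \eqref{eq:secant},
\[
\Phi_\tau(V_1)-\Phi_\tau(V_2)=S_\tau(V_1-V_2).
\]
So \eqref{eq:wc} shows that $\Phi_\tau$ is a contraction with constant $1-\tau\alpha/2$. Banach's theorem gives a solution in $\mathcal S$ and the estimate in (iii).

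Two solutions in $L^2_\uu$ coincide by Theorem~\ref{thm:decay}, applied with $m_1=m_2$ and any common bound $M$. For $U^0=0$, the numbers $a,b,M$ depend only on $K,k,R,\beta_0$. Thus \eqref{eq:apriori} follows from Lemma~\ref{lem:barrier}(ii), \eqref{eq:fix} and \eqref{eq:Y}. Finally, (ii) follows from Theorem~\ref{thm:decay}.
\end{proof}

\subsection{Discussion of the assumption and examples}

\begin{remark}\label{rem:nec}
For $m\ge0$, Assumption~\ref{as:m} is necessary for a solution $V\in L^2_\uu$ to exist. Indeed, $f_\beta(\lambda)\ge ce^{-\beta\lambda}$ for $\lambda\ge-E$, so \eqref{eq:heat} gives $c\le\rho_V\le C$. Test $m=\rho_V+\Delta V$ with $\zeta_r=\zeta((\cdot-x)/r)$, where $\zeta\ge0$ is a fixed cutoff and $r\ge1$. This gives $cr^3-Cr\le\int\zeta_r\dd m\le Cr^3$, uniformly in $x$.
\end{remark}

In the examples, all measures satisfy Assumption~\ref{as:m} with the same constants.

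\begin{example}[Defects]
Let $m_1-m_2$ have compact support, as for vacancies, impurities or displaced atoms. By \eqref{eq:decay}, the norms of $V_1-V_2$ and $\rho_{V_1}-\rho_{V_2}$ in $L^2(B_1(z))$ decay exponentially in $|z|$. We may therefore test the difference of the two Poisson equations with a harmonic polynomial $h$, and find
\[
\int h\,(\rho_{V_1}-\rho_{V_2})=\int h\dd(m_1-m_2).
\]
So the electrons cancel the charge and all multipole moments of the defect, whatever its size and whatever the host.
\end{example}

\begin{example}[Forces]
Let $m_1=m_2$ on $B_r(z)$ with $r\ge1$, and put $w=V_1-V_2$. The right-hand side of \eqref{eq:decay} is at most $Ce^{-\mu r/2}$. On $B_1(z)$, the function $-\Delta w=\rho_{V_1}-\rho_{V_2}$ is bounded. By interpolation, its $L^4$ norm there is at most $Ce^{-\mu r/4}$. Interior regularity gives $|\nabla w(z)|\le Ce^{-\mu r/4}$. The electrostatic forces on a nucleus of charge $Z$ at $z$ in the two configurations differ by $Z\nabla w(z)$. Hence the nuclei within distance $O(\log(1/\varepsilon))$ determine the force to accuracy $\varepsilon$.
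\end{example}

\begin{example}[Periodic and random nuclei]\label{ex:random}
By uniqueness, the map $m\mapsto V$ commutes with translations. Periodic nuclei thus have a periodic solution, and the rate in Theorem~\ref{thm:main}(iii) does not depend on the size of the cell. By \eqref{eq:decay}, $V$ is a Lipschitz function of $V_m$ in a weighted $L^2$ space, so it depends measurably on $m$. Stationary random nuclei therefore have a stationary solution, at any strength of the disorder.
\end{example}

\section{Spatial decay of perturbations: Finite samples}\label{sec:finite}

\noindent Let $\Omega$ be a bounded open set and $m_\Omega=\one_\Omega m\neq0$. A neutral sample confined to $\Omega$ is described by a potential $V_\Omega\in L^2_\uu$ and a Fermi level $\varepsilon_F\in\R$ with
\begin{equation}\label{eq:finite}
V_\Omega=\frac1{4\pi|\cdot|}*(\rho_\Omega-m_\Omega)-\varepsilon_F,\qquad\rho_\Omega=\rho^\Omega_{V_\Omega},\qquad\int\rho_\Omega=m(\Omega).
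\end{equation}
A solution exists by a standard argument, cf.\ \cite{Ni93}. For $v\in L^2(\Omega)$ there is a unique $\varepsilon(v)$ such that $\rho^\Omega_{v-\varepsilon(v)}$ has integral $m(\Omega)$. By norm resolvent continuity and Weyl's bound on the eigenvalues, this density depends continuously on $v$ in $L^1$. Convolution with $|\cdot|^{-1}$ maps bounded sets of measures on $\overline\Omega$ into compact subsets of $L^2(\Omega)$. So Schauder's theorem applies to $v\mapsto(4\pi|\cdot|)^{-1}*(\rho^\Omega_{v-\varepsilon(v)}-m_\Omega)$.

We first estimate the effect of the wall at fixed potential. Put $d(x)=\dist(x,\R^3\setminus\Omega)$.

\begin{lemma}\label{lem:wall}
If $\|V\|_{L^2_\uu}\le M$, then $|\rho_V-\rho_V^\Omega|\le Ce^{-\nu d}$ almost everywhere, with $C=C(M,\beta)$ and $\nu$ as in Lemma~\ref{lem:response}.
\end{lemma}

\begin{proof}
Both densities are bounded, so it suffices to work on $B_1(x)$ with $r=d(x)\ge4$. Let $\eta$ be bounded and supported in $B_1(x)$. Let $\zeta\in C_c^\infty(B_r(x))$ equal one on $B_{r-1}(x)$, with derivatives bounded independently of $r$. For $\xi\in\mathcal C$, the resolvent $G^\Omega_\xi=(\xi-H_V^\Omega)^{-1}$ is uniformly bounded from $L^2$ to $H^1$. From $(\xi-H_V)\zeta G_\xi^\Omega=\zeta+[\Delta,\zeta]G_\xi^\Omega$ we get
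\[
\eta(G^\Omega_\xi-G_\xi)=\eta G_\xi\big(\zeta-1+[\Delta,\zeta]G^\Omega_\xi\big).
\]
The operator in parentheses is bounded, and the functions in its range vanish on $B_{r-1}(x)$. By \eqref{eq:G}, the product has Hilbert--Schmidt norm at most $Ce^{-\nu r}\|\eta\|$. The function $f_\beta^{1/2}$ is holomorphic on the sector, and Cauchy's formula gives
\[
\Big|\Big(\int\eta^2\rho_V^\Omega\Big)^{1/2}-\Big(\int\eta^2\rho_V\Big)^{1/2}\Big|\le\big\|\eta\big(f_\beta^{1/2}(H_V^\Omega)-f_\beta^{1/2}(H_V)\big)\big\|_{\HS}\le Ce^{-\nu r}\|\eta\| .
\]
Take for $\eta$ the indicator functions of shrinking balls, and use again that the densities are bounded.
\end{proof}

\begin{theorem}\label{thm:finite}
Let Assumption~\ref{as:m} hold, and let $V$ be the solution from Theorem~\ref{thm:main}. Suppose that for each $x\in\Omega$ the set $B_R(x)\cap\Omega$ contains a unit ball and has $m$-measure at least $k$. Then every solution of \eqref{eq:finite} satisfies
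\[
\|V_\Omega-V\|_{L^2(B_1(z))}+\|\rho_\Omega-\rho_V\|_{L^2(B_1(z))}\le Ce^{-c\,d(z)}\qquad\text{for all }z\in\R^3,
\]
where $C,c>0$ depend only on $K,k,R,\beta$.
\end{theorem}

After enlarging $R$, the hypothesis holds for all large balls and cubes.

\begin{proof}
We first bound $V_\Omega$ independently of $\Omega$. As in \eqref{eq:fix}, the function $U=V_\Omega-V_{m_\Omega}$ equals $Y*(V_\Omega+\rho_\Omega)$. So it is bounded and continuous, and it is the function $\Psi$ of Lemma~\ref{lem:barrier}.

Let $\Omega_1=\{x:\dist(x,\Omega)\le1\}$. Outside $\overline\Omega$, the potential $V_\Omega$ is harmonic and tends to $-\varepsilon_F$. By neutrality and Newton's theorem, its mean over every large sphere equals $-\varepsilon_F$. The strong maximum principle then shows that all values of $V_\Omega$ outside $\Omega_1$ lie between its minimum and its maximum on $\partial\Omega_1$.

Put $a=-\inf U$. We have $U\ge V_\Omega$ everywhere, and $U\le V_\Omega+C_K'$ on $\partial\Omega_1$ with $C'_K$ depending only on $K$. Hence there is $x_0\in\Omega_1$ with $U(x_0)\le-a+C_K'$. If $a\ge a_1:=a_0(K,R+2,C_K'+1)$, this contradicts Lemma~\ref{lem:barrier}(i). Therefore $V_\Omega\ge V_{m_\Omega}-a_1$.

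Put $b=\sup V_\Omega=\sup_{\Omega_1}V_\Omega$. On $\Omega_1$ we have $V_{m_\Omega}\le-kY(R+2)$. If $b\ge2C_{a_1}$, then Lemma~\ref{lem:barrier}(ii) gives
\[
b\le-kY(R+2)+b+C_{a_1}b^{-1/2}.
\]
This bounds $b$. We conclude that $\|V_\Omega\|_{L^2_\uu}\le M(K,k,R,\beta)$.

Now $V_\Omega$ solves \eqref{eq:rhf} on $\R^3$ for the signed measure $\tilde m=m_\Omega+\rho_{V_\Omega}-\rho_\Omega$. By Lemma~\ref{lem:wall},
\[
|m-\tilde m|\le\one_{\R^3\setminus\Omega}\,m+Ce^{-\nu d}.
\]
Since $d(z)\le d(y)+|z-y|$ and $\mu\le\nu$, the integral in \eqref{eq:decay} is at most $Ce^{-\mu d(z)/2}$. The claim follows from Theorem~\ref{thm:decay} and one more application of Lemma~\ref{lem:wall}.
\end{proof}

\section{Existence at zero temperature}\label{sec:zero}

\noindent At zero temperature, the rHF equation asks for a potential $V$ and an operator $\gamma$ with
\begin{equation}\label{eq:zero}
-\Delta V=\rho_\gamma-m,\qquad\one_{(-\infty,0)}(H_V)\le\gamma\le\one_{(-\infty,0]}(H_V).
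\end{equation}
Exponential decay cannot be expected here, since insulators screen a charge only partially \cite{CL10}. Nor is $V$ unique in general, since the Fermi level can move within a gap. However, the bound \eqref{eq:apriori} is uniform as $\beta\to\infty$.

For the random case, let $\mathbb Z^3$ act on a probability space by measure-preserving maps. A random measure, function or operator is called \emph{stationary} if this action corresponds to its translation in space. We write $Q=(0,1)^3$.

\begin{theorem}\label{thm:zero}
Under Assumption~\ref{as:m}, equation \eqref{eq:zero} has a solution with
\[
\|V-V_m\|_{H^2_\uu}+\|\rho_\gamma\|_{L^\infty}\le C(K,k,R).
\]
If $m$ is stationary and satisfies Assumption~\ref{as:m} almost surely with fixed constants, then $(V,\gamma)$ can be chosen stationary.
\end{theorem}

\begin{proof}
Let $V_n=V_m+U_n$ be the solution for $\beta_n=4^n$, $n\ge1$, and put $\gamma_n=f_{\beta_n}(H_{V_n})$.

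\emph{Step 1: Limit points are solutions.} By \eqref{eq:apriori}, $(U_n)$ is bounded in $H^2_\uu$. So every subsequence has a further subsequence along which $U_n\to U$ locally uniformly and $\gamma_n\to\gamma$ in the weak operator topology. Put $V=V_m+U$. Then $H_{V_n}\to H_V$ in the strong resolvent sense.

If $g$ is continuous with $0\le g\le\one_{(-\infty,-\epsilon]}$ for some $\epsilon>0$, then $f_{\beta_n}\ge g-e^{-\beta_n\epsilon}$. Hence $\gamma\ge g(H_V)$. Letting $g$ increase to $\one_{(-\infty,0)}$ gives the lower bound in \eqref{eq:zero}. The upper bound is proved in the same way.

By \eqref{eq:H2}, the operators $(1-\Delta)\gamma_n(1-\Delta)$ are uniformly bounded, so they also converge weakly. The operator $(1-\Delta)^{-1}\eta^2(1-\Delta)^{-1}$ is trace class for bounded $\eta$ with compact support. It follows that $\int\eta^2\rho_{\gamma_n}\to\int\eta^2\rho_\gamma$. The Poisson equation and \eqref{eq:apriori} therefore pass to the limit. This proves the first claim.

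\emph{Step 2: In the stationary case, the electric fields converge.} By Example~\ref{ex:random}, $U_n$ and $\gamma_n$ are stationary. Fix $n$, and put $w=V_n-V_{n+1}\in H^2_\uu$ and $\Lambda=(0,L)^3$. Write $f=f_{\beta_n}$ and $\tilde f=f_{\beta_{n+1}}$. Let $(\lambda_j,\varphi_j)$ and $(\tilde\lambda_l,\tilde\varphi_l)$ be the eigenpairs of $H=H^\Lambda_{V_n}$ and $\tilde H=H^\Lambda_{V_{n+1}}$. Integration by parts, Lemma~\ref{lem:wall} and $w=H-\tilde H$ give
\begin{align*}
\int_\Lambda|\nabla w|^2&=\tr\big(w(f(H)-\tilde f(\tilde H))\big)+O(L^2)\\
&=\sum_{j,l}(\lambda_j-\tilde\lambda_l)\big(f(\lambda_j)-\tilde f(\tilde\lambda_l)\big)|\langle\varphi_j,\tilde\varphi_l\rangle|^2+O(L^2).
\end{align*}
The constant in $O(L^2)$ is deterministic but may depend on $n$. For $t\in[0,1]$, $\lambda\in\R$ and $\beta\ge2$ we have
\[
\lambda(f_\beta(\lambda)-t)\le\frac{|\lambda|}{1+e^{\beta|\lambda|}}\le\frac{e^{-\lambda}}\beta .
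\]
So the double sum is at most $4^{-n}(\tr e^{-H}+\tr e^{-\tilde H})$. By \eqref{eq:heat}, this is at most $C4^{-n}L^3$ with $C$ independent of $n$. We take expectations, divide by $L^3$ and let the integer $L$ tend to infinity. This gives $\mathbb E\int_Q|\nabla(U_n-U_{n+1})|^2\le C4^{-n}$. Thus $\nabla U_n$ converges in $L^2_{\mathrm{loc}}$ almost surely.

\emph{Step 3: Selection of a stationary limit.} Fix a realization for which $\nabla U_n$ converges. All limit points from Step~1 then have the same density, and their potentials differ by constants. The largest of these potentials is $V^*=V_m+\limsup_nU_n$, which is measurable and stationary. Let $(V^*,\gamma^*)$ be a limit point. If $(V^*-c,\gamma)$ is another one with $c>0$, then
\[
\gamma\ge\one_{(-\infty,c)}(H_{V^*})\ge\one_{(-\infty,0]}(H_{V^*})\ge\gamma^* .
\]
The densities agree, so $\gamma=\gamma^*$. Hence every weak limit point of $(\gamma_n)$ belongs to
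\[
\mathcal G=\{\gamma:\ (V^*,\gamma)\text{ solves \eqref{eq:zero}}\}.
\]
This set is convex. It is weakly closed by the argument for the densities in Step~1.

For an orthonormal basis $(e_j)$, the map $\gamma\mapsto(2^{-j-l}\langle e_j,\gamma e_l\rangle)_{j,l}$ embeds the weakly compact set $\{0\le\gamma\le1\}$ affinely and homeomorphically into $\ell^2$. In this metric, $\dist(\gamma_n,\mathcal G)\to0$ almost surely. We apply Mazur's lemma in the Hilbert space of square-integrable $\ell^2$-valued random variables. It provides convex combinations of the tails $\{\gamma_l:l\ge n\}$, with deterministic coefficients, that converge almost surely. Their limit is stationary. It lies in $\mathcal G$ because the distance to a convex set is a convex function.
\end{proof}

We finally relate this to the variational problem of \cite{CLL13}, which we write in terms of the electric field. Let $\mathcal T(A)=\mathbb E\tr(\one_QA\one_Q)$ be the trace per unit volume. It is a faithful normal trace on stationary operators. Consider stationary operators $0\le\gamma'\le1$ with $\mathcal T(\gamma')<\infty$, and stationary fields $F$ with $-\operatorname{div}F=\rho_{\gamma'}-m$. Their energy per unit volume is
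\[
\mathcal E(\gamma',F)=\mathcal T(-\Delta\gamma')+\tfrac12\,\mathbb E\int_Q|F|^2 ,
\]
where $\mathcal T(A\gamma')$ means $\mathcal T(\sqrt{\gamma'}A\sqrt{\gamma'})$ in the sense of forms.

\begin{corollary}\label{cor:min}
In the stationary case of Theorem~\ref{thm:zero}, suppose also that $\|m\|_{L^2_\uu}$ is almost surely bounded by a constant. Let $V$ be the stationary potential constructed there. Then $(\gamma',F)$ minimizes $\mathcal E$ if and only if $F=\nabla V$ and $(V,\gamma')$ solves \eqref{eq:zero}.
\end{corollary}

\begin{proof}
Now $V$ itself is bounded in $H^2_\uu$. Let $(V,\gamma)$ be the stationary solution, and let $H_\pm$ be the positive and negative parts of $H_V$. Then $\mathcal T(H_V\gamma)=-\mathcal T(H_-)$ is finite. For a pair of finite energy, stationary integration by parts gives
\[
\mathbb E\int_Q\nabla V\cdot(F-\nabla V)=\mathbb E\int_QV(\rho_{\gamma'}-\rho_\gamma).
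\]
Expanding $|F|^2$ around $\nabla V$, we obtain
\[
\mathcal E(\gamma',F)-\mathcal E(\gamma,\nabla V)=\mathcal T(H_+\gamma')+\mathcal T\big(H_-(1-\gamma')\big)+\tfrac12\,\mathbb E\int_Q|F-\nabla V|^2 .
\]
All three terms are nonnegative, and they vanish exactly under the stated conditions.
\end{proof}

\section{Conclusion and future work}\label{sec:conclusion}

\noindent At positive temperature, the rHF equation with Coulomb interaction has a solution in $L^2_\uu$ exactly when the nuclei satisfy Assumption~\ref{as:m}. This solution is unique, screens every perturbation exponentially, and is the limit of finite neutral samples. The decay follows from a uniform coercivity bound and an exponential scaling. The bound on the potential persists at zero temperature and gives existence there.

Several questions remain. Our decay rate degenerates as $\beta\to\infty$, and we have not tried to optimize it. Poisson-distributed nuclei violate Assumption~\ref{as:m} and would require weights adapted to the realization. Finally, exchange-correlation terms destroy the monotonicity used in Theorem~\ref{thm:coercive}, so an extension to Kohn--Sham models will presumably need a stability condition.

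\begin{thebibliography}{99}

\bibitem{CDL08}
\'E.~Canc\`es, A.~Deleurence, and M.~Lewin.
A new approach to the modeling of local defects in crystals: the reduced Hartree--Fock case.
{\em Comm. Math. Phys.}, 281:129--177, 2008.

\bibitem{CE11}
\'E.~Canc\`es and V.~Ehrlacher.
Local defects are always neutral in the Thomas--Fermi--von Weizs\"acker theory of crystals.
{\em Arch. Ration. Mech. Anal.}, 202:933--973, 2011.

\bibitem{CLL13}
\'E.~Canc\`es, S.~Lahbabi, and M.~Lewin.
Mean-field models for disordered crystals.
{\em J. Math. Pures Appl.}, 100:241--274, 2013.

\bibitem{CL10}
\'E.~Canc\`es and M.~Lewin.
The dielectric permittivity of crystals in the reduced Hartree--Fock approximation.
{\em Arch. Ration. Mech. Anal.}, 197:139--177, 2010.

\bibitem{CLL98}
I.~Catto, C.~Le~Bris, and P.-L. Lions.
{\em The Mathematical Theory of Thermodynamic Limits: Thomas--Fermi Type Models}.
Oxford University Press, 1998.

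\bibitem{CLL01}
I.~Catto, C.~Le~Bris, and P.-L. Lions.
On the thermodynamic limit for Hartree--Fock type models.
{\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 18:687--760, 2001.

\bibitem{CO16}
H.~Chen and C.~Ortner.
QM/MM methods for crystalline defects. Part 1: Locality of the tight binding model.
{\em Multiscale Model. Simul.}, 14:232--264, 2016.

\bibitem{CZ22}
I.~Chenn and S.~Zhang.
On the reduced Hartree--Fock equations with a small Anderson type background charge distribution.
{\em J. Funct. Anal.}, 283, 2022.

\bibitem{CT73}
J.~M. Combes and L.~Thomas.
Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators.
{\em Comm. Math. Phys.}, 34:251--270, 1973.

\bibitem{GSW24}
S.~G\"ottlich, M.~Schaller, and K.~Worthmann.
Perturbations in PDE-constrained optimal control decay exponentially in space.
arXiv:2403.15056, 2024.

\bibitem{Ke81}
G.~P. Kerker.
Efficient iteration scheme for self-consistent pseudopotential calculations.
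{\em Phys. Rev. B}, 23:3082--3084, 1981.

\bibitem{Le20}
A.~Levitt.
Screening in the finite-temperature reduced Hartree--Fock model.
{\em Arch. Ration. Mech. Anal.}, 238:901--927, 2020.

\bibitem{LS77}
E.~H. Lieb and B.~Simon.
The Thomas--Fermi theory of atoms, molecules and solids.
{\em Adv. Math.}, 23:22--116, 1977.

\bibitem{NO17}
F.~Q. Nazar and C.~Ortner.
Locality of the Thomas--Fermi--von Weizs\"acker equations.
{\em Arch. Ration. Mech. Anal.}, 224:817--870, 2017.

\bibitem{Ni93}
F.~Nier.
A variational formulation of Schr\"odinger--Poisson systems in dimension $d\le3$.
{\em Comm. Partial Differential Equations}, 18:1125--1147, 1993.

\bibitem{PK05}
E.~Prodan and W.~Kohn.
Nearsightedness of electronic matter.
{\em Proc. Natl. Acad. Sci. USA}, 102:11635--11638, 2005.

\bibitem{RS78}
M.~Reed and B.~Simon.
{\em Methods of Modern Mathematical Physics IV: Analysis of Operators}.
Academic Press, 1978.

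\bibitem{Si82}
B.~Simon.
Schr\"odinger semigroups.
{\em Bull. Amer. Math. Soc.}, 7:447--526, 1982.

\bibitem{Th20}
J.~Thomas.
Locality of interatomic interactions in self-consistent tight binding models.
{\em J. Nonlinear Sci.}, 30:3293--3319, 2020.

\end{thebibliography}
\end{document}
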